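\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\mmp}{\mathbb{P}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mc}{\mathbb{C}}
\newcommand{\md}{\mathbb{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assertion}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
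\title{Negligible perturbations of random walks and analytic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A particle performs the simple random walk on $\mz^d$ outside a set $A$. At the points of $A$ it makes bounded, uniformly elliptic jumps whose laws are otherwise arbitrary and may vary from point to point. We call $A$ negligible if no such modification affects Donsker's theorem, whatever the starting points. We find all negligible sets in the plane: $A\subset\mz^2$ is negligible if and only if the analytic capacity of its part in a disc of radius $r$ is $o(r)$, uniformly in the centre. The same condition for discs centred at the origin is necessary and sufficient for convergence to Brownian motion up to a change of time. In particular, the discrete four-corner Cantor set is negligible, although it has as many points as a line. For $d\geq 3$ we show that the critical dimension is $d-2$, and not $d-1$ as counting the visits to $A$ would suggest. The planar proof turns the Green function of the perturbed walk into a bounded function which is nearly analytic off $A$.
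\end{abstract}

\section{Introduction and main results}

We write $\Rightarrow$ for convergence in distribution. Processes indexed by $[0,\infty)$ are regarded as elements of the Skorokhod space with the $J_1$-topology. The open Euclidean ball is denoted by $B(x,r)$, and the cardinality of a set $N$ by $|N|$.

Let $S$ be the simple random walk on $\mz^d$ and $W$ a Brownian motion with covariance matrix $d^{-1}I$, both started at $0$. By Donsker's theorem, $n^{-1/2}S([n\cdot])\Rightarrow W$. When $d=1$, changing the transition probabilities at finitely many points may already turn the limit into a skew Brownian motion \cite{HS,IP}. When $d\geq 2$, such a change leaves the limit intact \cite{ST}. Our question is how far this stability goes: on which sets can the walk be modified at will without any effect on its scaling limit?

Let $A\subset\mz^d$. By a {\it perturbation on $A$} we mean a Markov chain $(X(k))_{k\geq 0}$ on $\mz^d$, or its transition probabilities $p$, such that $p(x,y)=1/(2d)$ whenever $x\notin A$ and $|y-x|=1$, and such that for some $\kappa>0$, $L\geq 1$ and all $x,y$
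\begin{equation}\label{ell}
p(x,y)\geq\kappa\quad\text{if } |y-x|=1,\qquad p(x,y)=0\quad\text{if } |y-x|>L.
\end{equation}
No symmetry, centring, periodicity or smallness is required. We call $A$ {\it negligible} if, for every perturbation on $A$ and every sequence of starting points $X(0)=x_n$,
\begin{equation}\label{don}
n^{-1/2}\big(X([n\cdot])-x_n\big)\ \Rightarrow\ W,\quad n\to\infty.
\end{equation}

The {\it analytic capacity} of a compact set $E\subset\mc$ is
$$
\gamma(E):=\sup|f'(\infty)|,\qquad f'(\infty):=\lim_{z\to\infty}zf(z),
$$
where the supremum is over all $f$ analytic on $\mc\setminus E$ with $|f|\leq 1$ and $f(\infty)=0$. It vanishes exactly when $E$ is removable for bounded analytic functions (see \cite{Tbook}). Identifying $\mz^2$ with $\mz+i\mz$, we put, for finite $N\subset\mz^2$,
$$
\Gamma(N):=\gamma\Big(\bigcup_{x\in N}\overline{B(x,1/4)}\Big).
$$

In the plane the question has the following complete answer.

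\begin{thm}\label{main}
A set $A\subset\mz^2$ is negligible if and only if
\begin{equation}\label{unif}
\lim_{r\to\infty}\ r^{-1}\sup_{x\in\mz^2}\Gamma\big(A\cap B(x,r)\big)=0.
\end{equation}
\end{thm}

There is a companion statement for one fixed starting point. Let $\cX(x,r)$ be the path of $X$ started at $x$, stopped on leaving $B(x,r)$, linearly interpolated and mapped by $z\mapsto(z-x)/r$. Let $\cW$ be the path of $W$ stopped on the unit circle. We regard these as {\it curves}: the distance between two curves is the infimum of their uniform distances over all increasing reparametrizations.

\begin{thm}\label{trace}
Let $A\subset\mz^2$. The convergence $\cX(0,r)\Rightarrow\cW$ as $r\to\infty$ holds for every perturbation on $A$ if and only if $\Gamma(A\cap B(0,r))=o(r)$.
\end{thm}

\begin{rem}
Since $\Gamma(N)\leq|N|/4$, a planar set is negligible whenever $\sup_x|A\cap B(x,r)|=o(r)$. For subsets of a coordinate axis $\Gamma(N)$ is comparable with $|N|$, so there this condition is also necessary.
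\end{rem}

\begin{rem}\label{cantor}
In general, size does not decide the matter. Let $A$ consist of all finite sums $\sum_{j\geq0}4^ja_j$ with $a_j\in\{0,3,3i,3+3i\}$. This set has order $r$ points in $B(0,r)$, and the mean number of visits of $S$ to $A$ by time $n$ has order $\sqrt n$, just as for a line. But the four-corner Cantor set has zero analytic capacity \cite{Gar}, so the capacities of its generations tend to zero and \eqref{unif} holds. Thus pushing the particle to the right at every point of $A$ creates no drift in the limit.
\end{rem}

\begin{rem}
Tolsa's solution of the Painlev\'e problem \cite{Tol} makes \eqref{unif} geometric. Up to absolute constants, $\gamma(E)$ is the supremum of the masses of measures $\mu$ on $E$ such that $\mu(B(z,t))\leq t$ for all $z,t$ and $\int R^{-2}\dd\mu^{\otimes3}\leq\mu(E)$, where $R$ is the circumradius of a triple of points. He also proved that
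\begin{equation}\label{semi}
\gamma(E\cup E')\leq C\big(\gamma(E)+\gamma(E')\big).
\end{equation}
Hence the union of two negligible planar sets is negligible.
\end{rem}

A set of dimension less than $d-1$ receives $o(\sqrt n)$ visits from $S$ by time $n$, and in the plane every such set is indeed negligible. In higher dimensions this is false. For $d\geq3$ and finite $N$, let $\capa(N):=\sum_{x\in N}\mmp\{x+S(k)\notin N\text{ for all }k\geq1\}$.

\begin{thm}\label{high}
Let $d\geq3$.

\noindent (a) If $\sup_x\capa(A\cap B(x,r))=o(r^{d-2})$, then $A$ is negligible. In particular, this is so if $\sup_x|A\cap B(x,r)|=o(r^{d-2})$.

\noindent (b) For every $s>d-2$ there are a set $A$ with $\sup_x|A\cap B(x,r)|=O(r^s)$ and a nearest-neighbour perturbation on $A$ for which \eqref{don} fails with $x_n=0$.
\end{thm}

For $d\geq3$ this identifies the critical dimension; we do not describe all negligible sets.

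Let us place these results in the literature. The subject goes back to Sinai's question about the Lorentz process modified in a bounded region. Sz\'asz and Telcs \cite{ST} settled its random walk version, and Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} the original one. Unbounded jumps are treated in \cite{PS}, and perturbations on subspaces of codimension two in \cite{Yar}. On the line, Iksanov and Pilipenko \cite{IP} identified the skew Brownian limit for a finite membrane. Their martingale method was carried over to periodic membranes on a hyperplane in \cite{BPP}, where the limit is again not Brownian in general. Recent accounts are \cite{IPMS,Pil}. In these works the perturbed set is finite or flat. For diffusions, drifts carried by irregular sets have been studied under a Kato condition \cite{BC}, which is a condition of size and excludes sets like the one in Remark \ref{cantor}. We know of no earlier necessary and sufficient condition on the set, nor of an earlier use of analytic capacity in this problem.

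Two ideas in the proof have precedents. The stationary density of an obliquely reflected planar Brownian motion was studied as the real part of an analytic function in \cite{HLS,BCMR}. Matching Laurent coefficients of localized Cauchy transforms is Vitushkin's method in rational approximation \cite{Vit}.

Section \ref{plane} proves the two planar theorems, sufficiency in Sections \ref{green} and \ref{clock} and necessity in Section \ref{nec}. Section \ref{space} deals with $d\geq3$. The proofs of the lemmas are collected in the Appendix.

\section{Proof of Theorems \ref{main} and \ref{trace}}\label{plane}

\subsection{A complex potential}

The letters $C,c$ denote positive constants which may depend on $\kappa$, $L$ and other fixed data, but not on $n$ or $r$. We write $\md:=B(0,1)$ and $\db:=(\partial_1+i\partial_2)/2$. A function on $\mz^2$ is extended to $\mc$ as a constant on each unit square centred at a lattice point. The Ahlfors--Beurling inequality $\area(E)\leq\pi\gamma(E)^2$ gives
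\begin{equation}\label{count}
|N|\leq16\,\Gamma(N)^2.
\end{equation}
{\it Discrete harmonic} means harmonic for $S$. We use two standard facts \cite[Section 1.7]{Law} about a function $u$ which is discrete harmonic in $B(z,s)$. Its differences of order $j\leq3$ in $B(z,s/2)$ are at most $Cs^{-j}\sup|u|$. If $u\geq0$, its values in $B(z,s/2)$ are comparable.

Let $p$ be a perturbation on $A\subset\mz^2$ and let $\rho:\mz^2\to[0,\infty)$. For each pair $(x,y)$, send the mass $\rho(x)p(x,y)$ from $x$ to $y$ along a fixed shortest lattice path. Let $J(u,v)$ be the net mass passing through the oriented edge $(u,v)$. The net outflow from $y$ equals
$$
\rho(y)-\sum_x\rho(x)p(x,y),
$$
and we say that $\rho$ is {\it invariant at $y$} if it vanishes. Define a function $\psi$ on the centres of the faces of $\mz^2$ by
\begin{equation}\label{cr}
\psi(\text{face to the left of }(u,v))-\psi(\text{face to the right of }(u,v))=-4J(u,v).
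\end{equation}
One counterclockwise turn around $y$ changes $\psi$ by $-4$ times the outflow from $y$. So in a disc or a square where $\rho$ is invariant, $\psi$ is well defined up to an additive constant. If instead there is one exceptional point with outflow $1$, then $\psi$ is defined modulo $4$. On edges at distance more than $L$ from $A$ the right-hand side of \eqref{cr} is $\rho(v)-\rho(u)$, and \eqref{cr} becomes the discrete Cauchy--Riemann system.

Let $\beta$ be the fourfold convolution of the indicator of $[-1/2,1/2]^2$. Set
$$
\Phi(z):=\sum_x\rho(x)\beta(z-x)+i\sum_w\psi(w)\beta(z-w),
$$
where $x$ runs over lattice points and $w$ over centres of faces, and a local branch of $\psi$ is used if necessary. The property on which everything rests is that $\re\Phi\geq0$, whatever $p$ may be.

\begin{lem}\label{pot}
Let $\rho$ be invariant in $B(z,s)$, where $s\geq100L$, and put $\delta:=\min(\dist(z,A),s)$. Then
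$$
|\rho(z)-\re\Phi(z)|+|\nabla\Phi(z)|\leq\frac{C\re\Phi(z)}{1+\delta},\qquad
|\db\Phi(z)|\leq\frac{C\re\Phi(z)}{(1+\delta)^3}.
$$
\end{lem}

The error $\db\Phi$ need not have small total mass, so we cannot simply discard it. The next lemma allows us to move it onto $A$. Let
$$
\cC g(z):=\frac1\pi\int\frac{g(w)}{z-w}\dd w
$$
be the Cauchy transform, where ${\rm d}w$ is area, so that $\db\,\cC g=g$. Let $\chi_x$ be the uniform probability density on $B(x,1/4)$.

\begin{lem}\label{sweep}
Let $\ell\geq1$, and let $N\subset\mz^2$ be a finite set of at least two points with mutual distances at least $\ell$. Let $g$ be a measurable function with $|g|\leq\ell^{-3}$ which vanishes at distance more than $3\ell$ from $N$. Then there are complex numbers $(\alpha_x)_{x\in N}$ with $\sum\alpha_x=\int g$ such that $h:=\cC(g-\sum\alpha_x\chi_x)$ satisfies
$$
\sup|h|\leq C/\ell,\qquad\int|h|\leq C|N|^{1/2}\diam N,
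$$
with an absolute constant $C$.
\end{lem}

It leads to the following removability statement.

\begin{lem}\label{remov}
Let $U\subset\md$ be open, $r_n\to\infty$, $A_n\subset\mz^2\cap B(0,r_n)$ and $\Gamma(A_n)=o(r_n)$. Let $F_n\in C^1(r_nU)$ satisfy
$$
|F_n|\leq1,\qquad|\db F_n(z)|\leq C\big(1+\min(\dist(z,A_n),r_n)\big)^{-3}.
$$
Then a subsequence of $F_n(r_n\cdot)$ converges in measure on $U$ to an analytic function.
\end{lem}

We also need a fact about martingales.

\begin{lem}\label{pred}
Let $V$ be a complex predictable sequence with $V(0)=0$, and suppose that $\sup_k|V(k)-N(k)|\leq\ve$ almost surely for some martingale $N$. Then, for $t>0$,
$$
\mmp\{\sup_k|V(k)|>t\}\leq4\ve t^{-2}\,\me\sum_{k\geq1}|V(k)-V(k-1)|.
$$
\end{lem}

\subsection{The Green function and the shape of the path}\label{green}

In this section we work under the following assumption.

\medskip
\noindent (H) $r=r_n\to\infty$, and $p_n$ is a perturbation on a set $A_n\subset B(0,r/2)$, where $\Gamma(A_n)=o(r)$ and the constants $\kappa$, $L$ do not depend on $n$.
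\medskip

\noindent Let $X$ move according to $p_n$ and let $\tau$ be its exit time from $B(0,r)$. Put
$$
G_n(x,y):=\me_x\sum_{k<\tau}\1_{\{X(k)=y\}},\qquad
G(a,z):=\frac2\pi\log\Big|\frac{1-\bar az}{z-a}\Big|.
$$
Thus $G$ is the Green function of $\Delta/4$ in $\md$.

\begin{assertion}\label{gr}
Assume (H), and let $x_n/r\to a$, where $|a|\leq2/3$. Then $G_n(x_n,r\cdot)\to G(a,\cdot)$ in measure on $\md$. Moreover, $G_n(x_n,y)\leq C$ for $|y|\geq3r/4$ and large $n$.
\end{assertion}

\begin{proof}
The function $\rho:=G_n(x_n,\cdot)$ has outflow $1$ at $x_n$ and is invariant elsewhere in $B(0,r)$. For large $n$ it is discrete harmonic in $\{0.7r<|y|<r\}$. Let $\rho^0$ be the Green function of $S$ in $B(0,r)$ with pole at $0$. By \cite[Proposition 1.6.7]{Law},
$$
\rho^0(y)=(2/\pi)\log(r/|y|)+O(1/r),\qquad r/2\leq|y|<r.
$$
Let $m$ be the minimum of $\rho$ on the ring $\{||y|-3r/4|\leq1\}$. The maximum principle gives $\rho\geq cm\rho^0$ for $|y|\geq3r/4$. The sum of $\rho(y)/4$ over all edges $(y,y')$ leaving $B(0,r)$ is the total exit probability $1$, and the same is true of $\rho^0$. Hence $m\leq C$. Harnack's inequality on the ring and the maximum principle now yield
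\begin{equation}\label{bdry}
\rho(y)\leq C\rho^0(y),\qquad|y|\geq3r/4.
\end{equation}
This proves the second assertion.

Away from $x_n$ and from the boundary, the potential $\Phi$ of $\rho$ is defined modulo $4i$. Therefore
$$
F_n:=\exp(-\pi\Phi/2)
$$
is single valued, and $|F_n|\leq1$. Since $te^{-\pi t/2}$ is bounded for $t\geq0$, Lemma \ref{pot} shows that Lemma \ref{remov} applies on every relatively compact open subset of $\md\setminus\{a\}$. Thus every subsequence has a further one along which $F_n(r\cdot)$ converges in measure to a function $F$ analytic in $\md\setminus\{a\}$. Being bounded, $F$ extends analytically to $\md$.

On compact subsets of $\{3/4<|z|<1\}$ the convergence is uniform, by the gradient bound in Lemma \ref{pot}. By \eqref{bdry}, we have $|z|^C\leq|F(z)|\leq1$ in this annulus. So $F$ is a finite Blaschke product with no zeros in the annulus. The function $\im\Phi$ changes by $-4$ along the circle of radius $0.9r$, so that $F_n$ has winding number one there. Consequently $F$ has exactly one zero $a'$, and this zero is simple.

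Suppose that $a'\neq a$, and let $U$ be a small disc around $a'$. Then $\Phi$ has a single-valued branch on $rU$. Lemma \ref{remov} applied to $\exp(-\pi\Phi/4)$ produces an analytic square root of $F$ on $U$, which is impossible at a simple zero. Hence $a'=a$ and $|F|=\exp(-\pi G(a,\cdot)/2)$. This means that $\re\Phi(r\cdot)\to G(a,\cdot)$ in measure.

Finally, $|A_n|=o(r^2)$ by \eqref{count}, so $\dist(r\cdot,A_n)\to\infty$ in measure. By Lemma \ref{pot} we may replace $\re\Phi$ with $\rho$.
\end{proof}

For $j=1,2$, put $u_{n,j}(x):=\me_x\big[(X(\tau)/r)^j\big]$, the power being complex. We claim that
\begin{equation}\label{harm}
\max_{x\in B(0,r)}|u_{n,j}(x)-(x/r)^j|\to0.
\end{equation}
Take a smooth $f$ which equals $0$ for $|z|\leq0.8$ and $z^j$ for $|z|\geq0.9$. If $x_n$ is as in Proposition \ref{gr}, then Dynkin's formula, bounded convergence and Green's formula give
$$
u_{n,j}(x_n)=r^{-2}\sum_{|y|\geq3r/4}G_n(x_n,y)\big(\tfrac14\Delta f(y/r)+o(1)\big)
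\to\tfrac14\int_\md G(a,z)\Delta f(z)\dd z=a^j.
$$
Since $(x_n)$ is arbitrary, the convergence in \eqref{harm} is uniform over $|x|\leq2r/3$. The maximum principle extends it to the remaining $x$, because $z$ and $z^2$ are discrete harmonic.

Now let $X(0)=0$. Define a martingale $M$ by $M(k):=u_{n,1}(X(k))$ for $k\leq\tau$, and continue it after $\tau$ with the increments of an independent copy of $S/r$. By \eqref{harm}, there are constants $\ve_n\to0$ such that
\begin{equation}\label{close}
\max_{k\leq\tau}|M(k)-X(k)/r|\leq\ve_n,\qquad\sup_k|M(k)-M(k-1)|\leq\ve_n.
\end{equation}
With $(\cF_k)$ the underlying filtration, put
\begin{align*}
V(k)&:=\sum_{j=1}^k\me\big[(M(j)-M(j-1))^2\,\big|\,\cF_{j-1}\big],\\
\Theta(k)&:=\sum_{j=1}^k\me\big[|M(j)-M(j-1)|^2\,\big|\,\cF_{j-1}\big].
\end{align*}
The sequence $V$ is constant after $\tau$, and its expected total variation is at most $\me\Theta(\tau)=\me|M(\tau)-M(0)|^2\leq C$. Further, $M(k\wedge\tau)^2-V(k)$ is a martingale, and $M(k\wedge\tau)^2$ is uniformly within $o(1)$ of the martingale $u_{n,2}(X(k\wedge\tau))$. By Lemma \ref{pred},
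\begin{equation}\label{conf}
\sup_k|V(k)|\to0\quad\text{in probability}.
\end{equation}

The predictable quadratic variations of $\re M$ and $\im M$ are $(\Theta\pm\re V)/2$, and their predictable covariation is $(\im V)/2$. The times $k(t):=\max\{k:\Theta(k)\leq t\}$ are stopping times, $|\Theta(k(t))-t|\leq\ve_n^2$, and $M$ does not move on steps where $\Theta$ does not. The martingale functional central limit theorem \cite[Theorem 7.1.4]{EK} therefore gives $M(k(\cdot))\Rightarrow W$. Stopping at the exit from a disc is almost surely continuous at $W$, so \eqref{close} implies $\cX(0,r/2)\Rightarrow\cW$.

This proves sufficiency in Theorem \ref{trace}. Indeed, given a perturbation on $A$, replace its jumps from points outside $B(0,r/2)$ by those of $S$. This does not change $\cX(0,r/2)$, and (H) holds along every sequence $r\to\infty$.

\subsection{Analysis of the clock}\label{clock}

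Now assume \eqref{unif}. It remains to exclude traps, that is, small regions where the particle spends a long time. Fix $\kappa$ and $L$, and let $\cP$ be the class of all perturbations with these constants on lattice translates of $A$. This class is closed under the replacement just described.

For a square $Q$ with sides parallel to the axes, let $5Q$ be the concentric square five times as large, and let $m_Q$ be a median of $\rho$ on $Q$ with respect to area.

\begin{lem}\label{rh}
Assume \eqref{unif}. There are $s_0$ and $C$ such that, whenever $p\in\cP$, the side of $Q$ is at least $s_0$, and $\rho$ is positive and invariant in $5Q$,
$$
\int_Q\rho^2\leq Cm_Q^2\area(Q).
$$
\end{lem}

Let (H) hold with $p_n\in\cP$, and let $x_n$ be as in Proposition \ref{gr}. By that proposition, the medians of $G_n(x_n,r\cdot)$ on a fixed square are bounded. Hence Lemma \ref{rh} and \eqref{bdry} bound $G_n(x_n,r\cdot)$ in $L^2(\md\setminus B(a,\delta))$ for each $\delta>0$, and so
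\begin{equation}\label{off}
G_n(x_n,r\cdot)\to G(a,\cdot)\quad\text{in }L^1(\md\setminus B(a,\delta)).
\end{equation}

To treat the pole, let $T(s)$ be the supremum, over $p\in\cP$ and $x$, of the mean exit time from $B(x,s)$ of the chain started at $x$. It is finite by \eqref{ell}. Fix $\delta\in(0,1/10)$, and take $y\in B(0,r)$ with $|y-x_n|\geq2\delta r$. Put $e:=(y-x_n)/|y-x_n|$. The function
$$
x\mapsto\re\big(\bar e\,(u_{n,1}(x)-x_n/r)\big)
$$
is $p_n$-harmonic in $B(0,r)$. By \eqref{harm} it is at least $2\delta-o(1)$ at $y$, at most $\delta+o(1)$ on $B(x_n,\delta r)$, and at most $2$ at $X(\tau)$. So, for large $n$, the chain started at any such $y$ leaves $B(0,r)$ before visiting $B(x_n,\delta r)$ with probability at least $\delta/3$. A passage from $B(x_n,\delta r)$ to the complement of $B(x_n,2\delta r)$ takes mean time at most $T(3\delta r)$. The strong Markov property gives
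\begin{equation}\label{pole}
\sum_{y\in B(x_n,\delta r)}G_n(x_n,y)\leq3\delta^{-1}T(3\delta r)\quad\text{for large }n.
\end{equation}

Apply \eqref{off} and \eqref{pole} with $x_n=0$, noting that $\int_\md G(a,z)\dd z=1-|a|^2$. As the sequences $r_n$ and $p_n$ are arbitrary,
$$
T(r/2)\leq2r^2+3\delta^{-1}T(3\delta r)\quad\text{for all large }r.
$$
For $\delta=1/216$ this says that $t(s):=T(s)/s^2$ satisfies $t(s)\leq8+t(s/36)/2$ for large $s$. Therefore $T(s)\leq Cs^2$ for $s\geq1$.

Returning to arbitrary $\delta$, we see that the sum in \eqref{pole} is at most $C\delta r^2$, with $C$ independent of $\delta$. Together with \eqref{off}, this gives $r^{-2}\me_{x_n}\tau\to1-|a|^2$. The function $\me_x\tau+|x|^2-r^2$ is discrete harmonic for $r/2\leq|x|<r$ and is $O(r)$ on the outer boundary. Hence
\begin{equation}\label{time}
\max_{x\in B(0,r)}\big|r^{-2}\me_x\tau-1+|x/r|^2\big|\to0.
\end{equation}

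By \eqref{close} and \eqref{time}, the sequence $|M(k\wedge\tau)|^2-(k\wedge\tau)/r^2$ is uniformly within $o(1)$ of the martingale $1-r^{-2}\me[\tau\,|\,\cF_k]$. Since $|M|^2-\Theta$ is a martingale, Lemma \ref{pred} applies to $\Theta(k)-k/r^2$. This sequence is constant after $\tau$, and its expected total variation is at most $\me\Theta(\tau)+r^{-2}\me\tau\leq C$. Thus $\sup_k|\Theta(k)-k/r^2|\to0$ in probability. With \eqref{conf}, the martingale functional central limit theorem gives $M([r^2\cdot])\Rightarrow W$.

Finally, take a perturbation on $A$, starting points $x_n$ and $R>0$. Put $r=R\sqrt n$, translate $x_n$ to the origin, and remove the perturbation outside $B(0,r/2)$. We have shown that $RM([n\cdot])\Rightarrow W$. By \eqref{close}, the process in \eqref{don} stays within $o(1)$ of $RM([n\cdot])$ until it leaves $B(0,R/2)$. Letting $R\to\infty$ proves sufficiency in Theorem \ref{main}.

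\subsection{Necessity}\label{nec}

Suppose that $\Gamma(A\cap B(x_n,r_n))\geq cr_n$ for some $x_n\in\mz^2$ and $r_n\to\infty$. We construct a nearest-neighbour perturbation on $A$ for which $\cX(x_n,4r_n)$ does not converge to $\cW$. This proves necessity in Theorem \ref{main} and, with $x_n=0$, in Theorem \ref{trace}.

Passing to a subsequence, we may assume that
$$
R_n:=\max_{j<n}(|x_j|+4r_j)=o(r_n),\qquad-x_n/r_n\to z_*\in\mc\cup\{\infty\}.
$$
The sets $A_n:=(A\cap B(x_n,r_n))\setminus B(0,R_n)$ are disjoint, and $\Gamma(A_n)\geq cr_n$ for large $n$ by \eqref{semi}. Only such $n$ are considered below.

\medskip
\noindent {\sc Step 1: a perturbation on $A_n$.}
Choose $f$ admissible in the definition of $\Gamma(A_n)$ with $|f'(\infty)|\geq\Gamma(A_n)/2$. Extend $f$ by zero, and convolve it with a fixed smooth radial probability density supported in $B(0,1/4)$. The result $\tilde f$ is bounded by $1$. The function $g:=\db\tilde f$ is bounded by $C$ and vanishes at distance more than $1/2$ from $A_n$. By Liouville's theorem $\tilde f=\cC g$, whence $\int g=\pi f'(\infty)$.

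Lemma \ref{sweep} with $\ell=1$ and $N=A_n$ provides numbers $\alpha_x$ with $|\cC(\sum\alpha_x\chi_x)|\leq C$ and $\sum\alpha_x=\pi f'(\infty)$. Note that $\cC\chi_x(z)=1/(\pi(z-x))$ for $|z-x|\geq1/4$, and $\cC\chi_x(x)=0$. Integrating over the circles $|z-x|=1/2$, and evaluating at lattice points, we obtain
\begin{equation}\label{alpha}
|\alpha_x|\leq C,\qquad\sup_{y\in\mz^2}\Big|\sum_{x\neq y}\frac{\alpha_x}{y-x}\Big|\leq C,\qquad\Big|\sum_x\alpha_x\Big|\geq cr_n.
\end{equation}

Let $P^0$ be the transition operator of $S$ and $\mathsf a$ its potential kernel, so that $(P^0-I)\mathsf a=\1_{\{0\}}$. By \cite{FU},
$$
\mathsf a(y)=\frac2\pi\log|y|+{\rm const}-\frac{\re(y^4)}{6\pi|y|^6}+O(|y|^{-4}).
$$
Hence $\mathsf a(y+e_j)-\mathsf a(y-e_j)=(4/\pi)y_j/|y|^2+O(|y|^{-3})$ for the basis vectors $e_1,e_2$. Put $m(x)=m_1(x)+im_2(x):=\ve\alpha_x$ on $A_n$ and $m:=0$ elsewhere, and define
\begin{align*}
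\rho(y)&:=1+\sum_x\sum_{j=1}^2m_j(x)\big(\mathsf a(y-x+e_j)-\mathsf a(y-x-e_j)\big)\\
&\phantom{:}=1+\frac4\pi\re\sum_{x\neq y}\frac{m(x)}{y-x}+O(\ve).
\end{align*}
By \eqref{alpha} we can fix $\ve>0$, independently of $n$, so that $1/2\leq\rho\leq2$ and $|m|/\rho\leq1/8$. Then
$$
p_n(x,x\pm e_j):=\frac14\pm\frac{m_j(x)}{\rho(x)}
$$
is a perturbation on $A_n$ with $\kappa=1/8$. Since
$$
(P^0-I)\rho=\sum_{x,j}m_j(x)\big(\1_{\{x-e_j\}}-\1_{\{x+e_j\}}\big),
$$
the function $\rho$ is invariant for $p_n$ on all of $\mz^2$.

\medskip
\noindent {\sc Step 2: it has a macroscopic effect.}
Let $\tau_n$ be the exit time from $B(x_n,4r_n)$. For the chain $p_n$, with transition operator $P_n$, put $b_n(x):=\me_xX(\tau_n)-x$. In $B(x_n,4r_n)$ we have $|b_n|\leq9r_n$ and $(I-P_n)b_n=2m/\rho$. In particular, $b_n$ is discrete harmonic for $r_n<|x-x_n|<4r_n$. Along a subsequence, $r_n^{-1}b_n(x_n+r_n\cdot)$ converges locally uniformly on $\{1<|z|<4\}$ to a continuous function $b$.

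We claim that $b\not\equiv0$. Take a smooth $\phi$ equal to $1$ on $B(0,2)$ and to $0$ outside $B(0,3)$, and put $\phi_n(x):=\phi((x-x_n)/r_n)$. Invariance of $\rho$ gives
$$
\sum_x\rho(x)\,(I-P_n)(\phi_nb_n)(x)=0.
$$
The terms with $|x-x_n|<3r_n/2$ add up to $2\sum m(x)$. If $b\equiv0$, then in the region $3r_n/2\leq|x-x_n|\leq3r_n+1$ the discrete harmonic function $b_n$ is $o(r_n)$ and its first differences are $o(1)$. Each of the remaining $O(r_n^2)$ terms is then $o(1/r_n)$, uniformly. So $\sum m(x)=o(r_n)$, contrary to \eqref{alpha}.

Thus there are a closed disc $D\subset\{1<|z|<4\}$ with $z_*\notin D$ and a unit complex number $e$ such that $\re(\bar eb)\geq c$ on $D$.

\medskip
\noindent {\sc Step 3: one perturbation for all scales.}
Let $p$ agree with $p_n$ on $A_n$ for each $n$, and with the simple random walk elsewhere. Then $p=p_n$ on $B(x_n,4r_n)\setminus B(0,R_n)$. Start the chain $p$ at $x_n$, and let $\sigma_n$ be the time of its first visit to $x_n+r_nD$.

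Suppose that $\cX(x_n,4r_n)\Rightarrow\cW$. Then $\mmp\{\sigma_n<\tau_n\}$ has a positive limit and, since $W$ is a martingale,
\begin{equation}\label{nodrift}
\me\big[X(\tau_n)-X(\sigma_n);\,\sigma_n<\tau_n\big]=o(r_n).
\end{equation}
Planar Brownian motion started in $D$ does not hit $z_*$. So the probability of visiting $B(0,R_n)$ between $\sigma_n$ and $\tau_n$ tends to zero. From time $\sigma_n$ until such a visit or until $\tau_n$, the chain moves according to $p_n$. Therefore the left-hand side of \eqref{nodrift} equals
$$
\me\big[b_n(X(\sigma_n));\,\sigma_n<\tau_n\big]+o(r_n).
$$
Along the subsequence of Step 2 its modulus is at least $cr_n$. This contradiction finishes the proof of Theorems \ref{main} and \ref{trace}.

\section{Proof of Theorem \ref{high}}\label{space}

We use the following standard facts for $d\geq3$ (see \cite[Chapters 1 and 2]{Law}). The point probabilities of $S(k)$ are at most $Ck^{-d/2}$, and the Green function of $S$ is at most $C(1+|x-y|)^{2-d}$. The probability of hitting a finite set $N$ is the Green potential of a measure on $N$ of mass $\capa(N)$. For
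$$
Q_R:=\{0,\ldots,R-1\}^d,\qquad Q_R^*:=\{-R,\ldots,2R-1\}^d,
$$
the Green function of the walk killed outside $Q_R^*$ is at least $cR^{2-d}$ on $Q_R\times Q_R$.

\subsection{Sets of small capacity}

Fix $x\in\mz^d$. Call a probability law {\it $r$-spread} if it is supported in $B(x,r)$ and its point masses are at most $C_1r^{-d}$. Here $C_1$ is a large constant depending only on $d$.

Run the simple random walk for $r^2$ steps from an $r$-spread law, where $r$ is an integer. It leaves $B(x,4r)$ with probability at most $1/9$, by Doob's inequality. It hits $A\cap B(x,4r)$ with probability at most
$$
CC_1r^{2-d}\capa(A\cap B(x,4r)),
$$
which is at most $1/4$ for $r\geq r_0$, with an integer $r_0$ independent of $x$. So with probability at least $1/2$ neither happens. Conditionally on this event, the final position has point masses at most $2Cr^{-d}$, and its law is $4r$-spread by the choice of $C_1$.

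Start from the uniform law on $B(x,r_0)$ and iterate. The walk avoids $A$ for $16^{j-1}$ steps with probability at least $2^{-j}$. Hence, for each $n$, there is a point of $B(x,r_0)$ from which $A$ is avoided for $n$ steps with probability at least $cn^{-1/4}$. By \eqref{ell}, the perturbed chain gets from $x$ to that point within $n_0:=dr_0$ steps with probability at least $\kappa^{n_0}$. It follows that the events
$$
E_k:=\{X(k)\in A,\ X(j)\notin A\text{ for }k+n_0<j\leq k+n\},\qquad0\leq k\leq n,
$$
satisfy $\mmp(E_k)\geq cn^{-1/4}\,\mmp\{X(k)\in A\}$. At most $n_0+1$ of them can occur together. So the mean number of visits to $A$ by time $n$ is $O(n^{1/4})$, uniformly in the starting point.

Couple $X$ and $S$ so that their steps agree whenever $X$ is outside $A$. Then $\me\max_{k\leq n}|X(k)-X(0)-S(k)|=O(n^{1/4})$, and part (a) follows.

\subsection{A thin set which steers the particle}

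We let a controller choose the steps, possibly using the past. At a point of the perturbed set the controller may use the symmetric step, or a {\it biased} step in which the probabilities of some pair of opposite directions are $3/(4d)$ and $1/(4d)$. Elsewhere the step is symmetric.

Let $c_0\in(0,1/(2d^{3/2})]$ be a constant, depending only on $d$, to be fixed below. Call $N\subset Q_R$ an {\it $R$-steering set} if, for every $x\in Q_R$ and every unit vector $e$, some strategy with biased steps only on $N$ achieves
$$
\me_x\,e\cdot(X(\tau)-x)\geq c_0R,
$$
where $\tau$ is the exit time from $Q_R^*$. The set $\{0\}$ is $1$-steering, as one sees by biasing the first step only. We shall assemble copies of a steering set into long thin tubes which catch the particle and carry it.

For a large integer $K$, put
$$
h:=\big[(K^2/\log K)^{1/(d-1)}\big],\qquad w:=\log^2K.
$$
Note that $h=o(K)$, because $d\geq3$. A {\it track} is a lattice line parallel to a coordinate axis whose other $d-1$ coordinates are multiples of $h$ in $[K/3,2K/3]$. Let $\cD$ consist of $0$ and of the points of $Q_K$ within distance $2w$ of a track. For large $K$,
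$$
|\cD|\leq CK(K/h)^{d-1}w^{d-1}\leq CK^{d-2}(\log K)^{2d-1}\leq K^s.
$$

\begin{assertion}\label{steer}
For a suitable $c_0$ and all large $K$, the following holds for every $R$: if $N$ is $R$-steering, then $R\cD+N$ is $KR$-steering.
\end{assertion}

\begin{proof}
Given $e$, choose a signed basis vector $u$ with $e\cdot u\geq d^{-1/2}$. Let $\Sigma$ be the union of the blocks $Ra+Q_R$ over all $a\in[K/3,2K/3]^d$ lying on tracks parallel to $u$.

First use symmetric steps only. From $x\in Q_{KR}$, the mean time spent in $\Sigma$ before leaving $Q_{KR}^*$ is at least
$$
c|\Sigma|(KR)^{2-d}\geq cR^2K^2h^{1-d}\geq cR^2\log K.
$$
A ball of radius $tR$, $t\geq1$, meets at most $Ct(1+(t/h)^{d-1})$ of the blocks. Summing over dyadic $t\leq CK$, we see that from a point of $\Sigma$ the mean time in $\Sigma$ is at most
$$
CR^2\sum_t\big(t^{3-d}+t^2h^{1-d}\big)\leq CR^2\log K.
$$
So $\Sigma$ is hit before the exit with probability at least $c_1$, where $c_1>0$ depends only on $d$. Fix $c_0:=\min\big(c_1/(5\sqrt d),\,1/(2d^{3/2})\big)$.

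Suppose that $\Sigma$ is hit at $Z_0$. We then pursue the moving target $y_j:=Z_0+jc_0Ru/2$ for $J:=[K/(2c_0)]$ rounds. Put $\Delta_j:=|Z_j-y_j|/R$, and abandon the pursuit if $\Delta_j>w$. Otherwise $Z_j$ lies in a block $Ra+Q_R$ with $a\in\cD$. In that case we apply the strategy for $Ra+N$ in the direction from $Z_j$ to $y_j$ (any direction if they coincide), and let $Z_{j+1}$ be the point of exit from $Ra+Q_R^*$. For large $K$ the whole pursuit takes place in $Q_{KR}$.

The increments of $\Delta_j$ are bounded by $C$. The inequality
$$
|v+\zeta|\leq|v|+\frac{v\cdot\zeta}{|v|}+\frac{|\zeta|^2}{2|v|}
$$
shows that their conditional mean is at most $-c_0/2+C/\Delta_j$. Hence, for some $\lambda>0$ depending only on $d$, each round increases $e^{\lambda\Delta_j}$ by at most $C$ in conditional mean. So the probability that some $\Delta_j$ exceeds $w$ is at most $(1+CJ)e^{-\lambda w}$, which tends to $0$ as $K\to\infty$, uniformly in $R$.

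If this does not happen, the displacement in the direction $e$ during the pursuit is at least $(K/(4\sqrt d)-w-1)R$. In any case it is at least $-\sqrt d\,KR$. For large $K$ its conditional mean is therefore at least $KR/(5\sqrt d)$. Before and after the pursuit we use symmetric steps, which contribute nothing to the mean. The total mean displacement is at least $c_1KR/(5\sqrt d)\geq c_0KR$.
\end{proof}

Fix such a $K$, and let $A$ be the set of finite sums $\sum_{j\geq0}K^ja_j$ with $a_j\in\cD$. Every cube $K^kz+Q_{K^k}$, $z\in\mz^d$, contains at most $K^{ks}$ points of $A$, which gives the growth bound in part (b). By Proposition \ref{steer}, the set $A\cap Q_{K^k}$ is $K^k$-steering.

Fix $a\in\cD\cap[K/3,2K/3]^d$. The cubes $K^ka+Q^*_{K^k}$, $k\geq1$, are disjoint, and $A$ contains $K^ka+(A\cap Q_{K^k})$. In each of these cubes consider the problem of maximizing the mean first coordinate of the exit point. There are finitely many states and actions, and the mean exit time is bounded uniformly over strategies. So choosing at each point a step which attains the maximum in the dynamic programming equation is optimal for all starting points at once. These choices define a nearest-neighbour perturbation on $A$ with $\kappa=1/(4d)$.

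Start this chain at $0$. Let $\sigma_k$ be the time of its first visit to $K^ka+Q_{K^k}$, and $\tau_k$ the time of its next exit from $K^ka+Q^*_{K^k}$. Let $H_k$ be the event that $\sigma_k$ precedes the exit from $B(0,dK^{k+1})$. Then
$$
\me\big[e_1\cdot(X(\tau_k)-X(\sigma_k));\,H_k\big]\geq c_0K^k\,\mmp(H_k).
$$
If \eqref{don} held, $\mmp(H_k)$ would have a positive limit and the left-hand side would be $o(K^k)$. This proves part (b).

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{pot}]
The function $\beta$ is nonnegative, of class $C^2$ and supported in $[-2,2]^2$. Its Fourier transform vanishes to fourth order on $2\pi\mz^2\setminus\{0\}$. By Poisson summation, for every translate $\Lambda$ of $\mz^2$ and every polynomial $q$ of degree at most two,
\begin{equation}\label{spline}
\sum_{w\in\Lambda}q(w)\beta(z-w)=(q*\beta)(z)=q(z)+\Delta q/6.
\end{equation}

Invariance at $y$ and \eqref{ell} give $\rho(y)\geq\kappa\rho(x)$ for the neighbours $x$ of $y$. Hence all values of $\rho$ within distance $10L$ of $z$ are comparable with $\re\Phi(z)$. Consequently $|J|\leq C\re\Phi(z)$ on the edges within distance $5$ of $z$. Together with \eqref{spline} for constant $q$, this proves the lemma when $\delta\leq100L$.

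Let $\delta>100L$. Then $\rho$ is nonnegative and discrete harmonic in $B(z,\delta-L)$. Its differences of order $j=1,2,3$ near $z$ are therefore at most $C\delta^{-j}\re\Phi(z)$. By \eqref{cr} the same holds for $\psi$. The case $j=1$ gives the first inequality.

By the case $j=3$, there are polynomials $q_1,q_2$ of degree at most two which approximate the values of $\rho$ and $\psi$ within distance $5$ of $z$ with error at most $\theta:=C\delta^{-3}\re\Phi(z)$. For such polynomials centred differences equal derivatives. So \eqref{cr} shows that $\partial_1q_1-\partial_2q_2=O(\theta)$ at the midpoints of nearby horizontal edges, and $\partial_2q_1+\partial_1q_2=O(\theta)$ at the midpoints of nearby vertical edges. Both functions are affine, whence $\db(q_1+iq_2)(z)=O(\theta)$. Since $\Delta q_1$ and $\Delta q_2$ are constants, \eqref{spline} gives $\db\Phi(z)=O(\theta)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sweep}]
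Write $g=\sum_{x\in N}g_x$, where $|g_x|\leq\ell^{-3}$ and $g_x$ vanishes at distance more than $3\ell$ from $x$. Let $x'$ be a point of $N\setminus\{x\}$ nearest to $x$, and put $d_x:=|x'-x|\geq\ell$. The discs $B(x,d_x/2)$ are disjoint. Define
$$
a_x:=\int g_x,\qquad b_x:=\frac1{x'-x}\int(w-x)g_x(w)\dd w,
$$
$$
\mu_x:=g_x-a_x\chi_x-b_x(\chi_{x'}-\chi_x).
$$
Then $\sum\mu_x=g-\sum\alpha_x\chi_x$ for some $\alpha_x$ with $\sum\alpha_x=\int g$. Also $|a_x|\leq C/\ell$ and $|b_x|\leq C/d_x$.

Put $t:=|z-x|$. The function $\mu_x$ is supported within distance $3d_x$ of $x$, and
$$
\int\mu_x=\int(w-x)\mu_x(w)\dd w=0,\qquad\int|w-x|^2|\mu_x(w)|\dd w\leq Cd_x.
$$
Expanding the Cauchy kernel around $x$ gives
\begin{equation}\label{far}
|\cC\mu_x(z)|\leq Cd_x/t^3,\qquad t\geq6d_x.
\end{equation}
Next, $|b_x\,\cC(\chi_{x'}-\chi_x)|\leq C/d_x$ everywhere. The function $|\cC(g_x-a_x\chi_x)|$ is at most $C/\ell$ everywhere, and at most $C/t^2$ for $t\geq6\ell$. Hence
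\begin{equation}\label{near}
|\cC\mu_x(z)|\leq C/(\ell+t),\qquad t<6d_x.
\end{equation}
In both cases
$$
|\cC\mu_x(z)|\leq C\int_{B(x,d_x/2)}(\ell+|z-w|)^{-3}\dd w.
$$
For \eqref{far} this uses $d_x\geq1$. For \eqref{near} it suffices to integrate over $B(x,(\ell+t)/14)$. Summing over the disjoint discs, we get
$$
|h(z)|\leq C\int_\mc(\ell+|w|)^{-3}\dd w\leq C/\ell.
$$

By \eqref{far} and \eqref{near}, $\int|\cC\mu_x|\leq Cd_x$. Disjointness gives $\sum d_x^2\leq C(\diam N)^2$, and the bound on $\int|h|$ follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{remov}]
Write $r=r_n$. Let $A'$ consist of $A_n$ and the two points $\pm\lceil10r\rceil$, and put $\delta(z):=\dist(z,A')$. For large $n$ we have $1+\delta\leq13r$ on $rU$. So $g:=\1_{rU}\,\db F_n$ satisfies $|g|\leq C(1+\delta)^{-3}$.

For $\ell=1,2,4,\ldots$ not exceeding $13r$, let $N_\ell$ be a maximal subset of $A'$ which contains the two added points and has mutual distances at least $\ell$. Up to a constant factor, Lemma \ref{sweep} applies to $g\1_{\{\ell\leq1+\delta<2\ell\}}$ and $N_\ell$. Let $h$ be the sum over $\ell$ of the resulting functions. Then $|h|\leq C$, and by \eqref{count}
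$$
r^{-2}\int_{rU}|h|\leq C\sum_\ell\min\big(\ell^{-1},|A'|^{1/2}/r\big)\to0.
$$
So it suffices to treat $\tilde F_n:=(F_n-h)(r\cdot)$. These functions are continuous and uniformly bounded on $U$. By Weyl's lemma they are analytic off
$$
E_n:=r^{-1}\bigcup_{x\in A_n}\overline{B(x,1/4)},
$$
and $\gamma(E_n)=\Gamma(A_n)/r\to0$.

Fix $\phi\in C_c^\infty(U)$ and put $f_n:=\phi\tilde F_n-\cC(\tilde F_n\db\phi)$. The functions $f_n$ are uniformly bounded on $\mc$, analytic off $E_n$, and zero at infinity. Choose a measurable $u$, vanishing outside $U$, with $|u|\leq1$ and $uf_n=|f_n|$ on $U$. The function
$$
H:=f_n\,\cC u-\cC(uf_n)
$$
is bounded by $C$ and satisfies $\db H=0$ off $E_n$. Moreover, $zH(z)\to-\pi^{-1}\int_U|f_n|$ as $z\to\infty$. By the definition of analytic capacity,
$$
\int_U|f_n|\leq C\gamma(E_n)\to0.
$$
In the interior of $\{\phi=1\}$, the functions $\tilde F_n-f_n=\cC(\tilde F_n\db\phi)$ are analytic and uniformly bounded. Montel's theorem and a diagonal argument over an exhaustion of $U$ finish the proof.
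\end{proof}

\begin{proof}[Proof of Lemma \ref{pred}]
Put $v_k:=V(k)-V(k-1)$, and let $\sigma$ be a bounded stopping time. Telescoping $|V(\sigma)-V(k)|^2$ gives
$$
|V(\sigma)|^2\leq2\sum_{k\geq1}\1_{\{k\leq\sigma\}}\re\big(\bar v_k\,(V(\sigma)-V(k-1))\big).
$$
Both $v_k$ and $\{k\leq\sigma\}$ are $\cF_{k-1}$-measurable. On this event, optional stopping for $N$ gives $|\me[V(\sigma)-V(k-1)\,|\,\cF_{k-1}]|\leq2\ve$. Thus $\me|V(\sigma)|^2\leq4\ve\,\me\sum|v_k|$. Take for $\sigma$ the minimum of $j$ and the first time at which $|V|>t$, and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rh}]
We first prove a Harnack inequality in measure: there is an absolute constant $H>1$ such that for every $\eta>0$, if $s_0$ is large enough, then under the assumptions of the lemma
\begin{equation}\label{hm}
\area\{z\in Q:\rho(z)>Hm_Q\}\leq\eta\area(Q).
\end{equation}
Take any sequence of admissible triples $(p_n,Q_n,\rho_n)$ in which the sides $s_n$ tend to infinity. After a lattice translation, the centre of $Q_n$ is within distance $1$ of the origin. The potential $\Phi_n$ is single valued on $4Q_n$. Adding a constant to $\psi$ and then multiplying $\rho_n$ and $\psi$ by a positive number, we may assume that on $Q_n$ the function $\im\Phi_n$ has median $0$ and $|\Phi_n|$ has median $1$.

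Put $r_n:=10s_n$, and let $U$ be the open square of side $0.3$ centred at $0$. By \eqref{unif} and Lemmas \ref{pot} and \ref{remov}, a subsequence of $1/(1+\Phi_n(r_n\cdot))$ converges in measure on $U$ to an analytic function $F$ with $|F-1/2|\leq1/2$. The normalization of $|\Phi_n|$ excludes $F\equiv0$. So $F$ has no zeros, by the open mapping theorem.

Thus $\Phi_n(r_n\cdot)$ converges in measure to the analytic function $\Phi_\infty:=1/F-1$, and $\re\Phi_\infty\geq0$. If $\re\Phi_\infty$ vanished somewhere, $\Phi_\infty$ would be an imaginary constant. The normalization of $\im\Phi_n$ would force this constant to be $0$, contrary to that of $|\Phi_n|$. So $\re\Phi_\infty$ is a positive harmonic function on $U$. By Lemma \ref{pot} and \eqref{count}, $\rho_n(r_n\cdot)$ converges to it in measure. Let $H$ be twice the Harnack constant for the central square of side $0.1$ in $U$. Along our subsequence, the proportion of $Q_n$ on which $\rho_n>Hm_{Q_n}$ tends to zero. This proves \eqref{hm}.

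Now take $\eta:=H^{-4}/10$ and the corresponding $s_0$. Consider the dyadic subsquares of $Q$ with side at least $s_0$; inequality \eqref{hm} applies to each of them. Since $\eta<1/8$, the median on such a square is at most $H$ times the median on its parent. Select the maximal subsquares $Q'$ with $m_{Q'}>Hm_Q$. They satisfy $m_{Q'}\leq H^2m_Q$. At least half of each lies in the set in \eqref{hm}, so their total area is at most $2\eta\area(Q)$.

Repeat the selection inside every selected square, counting $Q$ as generation $0$. Generation $k$ has total area at most $(2\eta)^k\area(Q)$. A smallest dyadic square which lies in a square of generation $k$, but in none of generation $k+1$, has median at most $H^{2k+1}m_Q$. Its side is less than $2s_0$, so by \eqref{ell} and invariance the values of $\rho$ on it are at most $C$ times this median. Hence
$$
\int_Q\rho^2\leq Cm_Q^2\area(Q)\sum_{k\geq0}(2\eta H^4)^k\leq Cm_Q^2\area(Q).
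$$
\end{proof}

\end{document}
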